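# Just-likely intersections of curves and hypersurfaces in $\mathcal A_g$ in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve and $W$ a hypersurface in $\mathcal A_g$ over $\overline{\mathbb F}_p$, both generically ordinary. We prove that the isogenous pairs are Zariski dense in $C\times W$, for every $p$ and every $g\ge2$. This settles the just-likely intersection conjecture of Asvin G., He and Shankar for curves and hypersurfaces in $\mathcal A_g$, and in full for $\mathcal A_2$. It follows that every non-isotrivial ordinary abelian fourfold over a global function field is isogenous to a Jacobian modulo infinitely many places.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$, $g\ge 2$ and $d=g(g+1)/2$. Let $\mathcal A_g$ be the moduli space over $k$ of principally polarized abelian varieties $(A_x,\lambda_x)$ of dimension $g$. The following is the Siegel case of [AHS, Conjecture 1], which originated at an AIM workshop.

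**Conjecture.** If $V_1,V_2\subset\mathcal A_g$ are generically ordinary subvarieties of complementary dimension, then the isogenous pairs are Zariski dense in $V_1\times V_2$.

A consequence singled out in [AHS] is that an abelian fourfold over a global field should be isogenous to a Jacobian modulo infinitely many primes.

### Previous results

The best results I know of, on this and other Shimura varieties, are the following.

- If $V_1$ is a point, the conjecture is Chai's theorem on ordinary Hecke orbits [Ch]. See [DvH] for Hodge type.
- Chai–Oort [CO, Proposition 7.3] and Asvin G. [As] treat products of modular curves. Asvin G., He and Shankar [AHS] treat two proper curves, one of them ample, in a Hilbert modular surface at a split prime. These proofs use a global or local product structure.
- Maulik–Shankar–Tang [MST] and Tayou [Ta] intersect a curve with the *special* divisors of an orthogonal Shimura variety. Jiang–Shankar–Yang [JSY] extend this to many non-ordinary curves.
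- Urbanik–Yang [UY] intersect the Torelli locus with the *special* subvarieties $\prod\mathcal A_{g_i}$, for large $p$ and positive expected dimension. They also treat intermediate Jacobians of cubic threefolds.
- Shankar–Tsimerman [ST] show that fourfolds in Newton strata of codimension at least two are isogenous to Jacobians of possibly reducible curves. Their argument does not apply to ordinary fourfolds.

To my knowledge, the case of an arbitrary curve and an arbitrary hypersurface was open for every $g\ge2$.

### New results

An isogeny $u:A_x\to A_y$ has *multiplier* $N$ if $u^*\lambda_y=N\lambda_x$.

**Theorem 1.1.** Let $C\subset\mathcal A_g$ be an irreducible curve and $W\subset \mathcal A_g$ an irreducible hypersurface, both locally closed and generically ordinary. Let $\ell\ne p$ be a prime. There is an integer $a\ge0$ such that
$$\{(x,y)\in C(k)\times W(k):\ \text{some isogeny }A_x\to A_y\text{ has multiplier }p^a\ell^b,\ b\ge0\}$$
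is Zariski dense in $C\times W$.

There is no hypothesis on $p$, on properness, on monodromy, or on the nature of $W$.

**Corollary 1.2.** The Conjecture holds for $\mathcal A_2$.

**Corollary 1.3.** Let $A$ be a non-isotrivial ordinary abelian fourfold over a global function field. At infinitely many places, the reduction of $A$ is geometrically isogenous to the Jacobian of a smooth curve of genus $4$.

A stronger form of the conjecture asks for prime-to-$p$ isogenies (see [UY]). Theorem 1.1 fixes the $p$-part of the multiplier, but I do not prove that $a=0$ is possible. I also do not treat number fields, or the case where $V_1$ and $V_2$ both have dimension at least two.

### Method

Herrero, Menares and Rivera-Letelier [HMR] study the iterates of a single normalized Hecke correspondence on the modular curve as a self-adjoint Markov operator. They show that ordinary orbits converge to the Gauss point. Modulo $p$, this says that the mass escapes from every proper closed subset (see also [GK]). We run this Markov chain on *subvarieties*, weighted by degree. The proof has three steps.

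1. Escape of mass shows that a suitable Hecke translate of any curve has very few points on a given set of codimension two (§3).
2. A logarithmic derivative argument, in the style of Mason and Stothers, produces many points on translates of $W$. It applies to curves tangent to a Serre–Tate direction whose height is large compared with their Euler characteristic (§4).
3. Suitable $p$-power isogenies produce such curves. They multiply the height by about $p^{2n}$ and the ramification by at most about $p^n$ (§5).

The use of $p$-power isogenies goes back to [CO] and [AHS]. Unlike those papers and [MST], we never estimate an intersection multiplicity with $W$ at a supersingular point or a cusp.

## 2. Setup

For an ordinary abelian variety $B$ over a field $E\supset k$, let $\Lambda(B)=T_pB(\overline E)$, and let $\Xi(B)=\Lambda(B^\vee)$ be the character lattice of its formal group. The map $\xi\mapsto\xi^*(dz/z)$ identifies $\Xi(B)\otimes_{\mathbb Z_p}E^{\rm sep}$ with the space of invariant differentials. A principal polarization identifies $\Lambda(B)$ with $\Xi(B)$.

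We write $\omega_B$ for the invariant differentials. When $B$ is semistable over the function field of a curve, $\omega_B$ also denotes the Hodge bundle of its semi-abelian model on the smooth projective curve.

Let $G=\mathrm{Sp}_{2g}(\mathbb Q_\ell)$, and let $U_0$ be its principal congruence subgroup of level $\ell^2$. For an open subgroup $U\subset U_0$, let $X_U$ classify ordinary principally polarized abelian varieties with a symplectic level-$U$ structure and a basis $\xi_1,\dots,\xi_g$ of $\Xi/p\Xi$. Put $X_0=X_{U_0}$ and $X_\infty=\varprojlim X_U$. The level structure forces semistable reduction.

The group $G$ acts on $X_\infty$ through $\ell$-power quasi-isogenies that preserve the polarization and the $\xi_i$. This action commutes with that of $\mathrm{GL}_g(\mathbb F_p)$. We use the following standard facts.

**(F1)** Each $X_U$ is smooth and irreducible of dimension $d$, and $X_\infty\to X_U$ is Galois with group $U$ [FC, IV and V.7].

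**(F2)** Let $\overline X_U$ be the normalization of the minimal compactification in $X_U$. Then $\det\omega$ extends to an ample line bundle $H$ on $\overline X_U$. Change-of-level maps and Hecke maps extend to finite morphisms preserving $H$. For a curve mapping to $X_U$, the degree of $H$ on its completion is $\deg\omega$ [FC, V.2], [La, §7.2].

**(F3)** The Kodaira–Spencer pairing $\kappa_B:\omega_B\times\omega_{B^\vee}\to\Omega^1_{E/k}$ satisfies
$$\kappa_B(u^*\alpha,\beta)=\kappa_{B'}(\alpha,u^{\vee*}\beta)\qquad\text{for }u:B\to B'.$$
It is symmetric for a principal polarization, and it gives $\mathrm{Sym}^2\omega\cong\Omega^1_{X_U}$. For a semistable family over a curve, it extends to the Hodge bundles with at most logarithmic poles at the bad fibres [FC, III.9].

**(F4)** Every $G$-orbit in $X_\infty(k)$ has dense image in $X_U$.

Indeed, Chai [Ch] proves density in $\mathcal A_g$ for multipliers $\ell^b$. The points with $b$ odd lie in the image of those with $b$ even under a finite correspondence. So the latter, which form the $G$-orbit, are already dense. Now use (F1).

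**(F5)** For a semistable abelian variety over the function field of a curve, $\deg\omega_B=\deg\omega_{B^\vee}$ [FC, V.3], [MB, IX.2].

By (F3), the forms $\theta_{ij}=\kappa(\xi_i,\xi_j)$, $i\le j$, are a $G$-invariant basis of $\Omega^1$. Let $\partial$ be the $G$-invariant vector field on which $\theta_{gg}$ equals $1$ and the other $\theta_{ij}$ vanish.

**Lemma 2.1.** Let $B$ be semistable and ordinary over the function field of a curve, with trivial Galois action on $\Xi(B)/p$. Then every $\xi\in\Xi(B)/p$ is a regular section of $\omega_B$.

*Proof.* The functional $d\xi$ on $\operatorname{Lie}B$ satisfies $d\xi(v^{[p]})=d\xi(v)^p$. At each place, the Lie algebra of the semi-abelian model is a lattice stable under $v\mapsto v^{[p]}$. Its image under $d\xi$ is zero or a fractional ideal stable under $p$-th powers. Hence the image is integral. ∎

### Test curves

Until §6, let $C$ be a smooth connected curve with a nonconstant morphism to $X_0$. Let $A/C$ be the corresponding family, and put $K=k(C)$.

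A *test curve* is a morphism $f=(f_C,f_X):\Gamma\to C\times X_U$ from a smooth connected curve, with $f_C$ nonconstant. Computing degrees on the smooth completion $\overline\Gamma$, put
$$\deg f=\deg f_C+\deg f_X^*H,\qquad \chi(\Gamma)=2\,\mathrm{genus}(\overline\Gamma)-2+\#(\overline\Gamma\smallsetminus\Gamma).$$
We call $f$ *directed* if $f_X^*\theta_{gg}\neq0$ and all other $f_X^*\theta_{ij}$ vanish.

For $\gamma\in G$, let $\pi_1,\pi_2:X_{U\cap\gamma^{-1}U\gamma}\to X_U$ be the projection and the map induced by $\gamma$. A component $\Gamma'$ of the pullback of $\Gamma$ by $\pi_1$ is a test curve via $f'=(f_C,\pi_2)$. A *translate* of $f$ is the result of finitely many such operations.

The cover $\Gamma'\to\Gamma$ is finite étale. It is tame at infinity because $U$ is pro-$\ell$. Therefore:

> $(*)$ Passing to a translate, or lifting to a smaller $U$, multiplies $\deg f$, $\deg f_X^*H$ and $\chi$ by the degree of the cover, and preserves directedness.

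Points are always counted without multiplicity.

## 3. The Hecke walk avoids codimension two

Put $V=C\times X_U$, which has dimension $d+1$.

**Proposition 3.1.** Let $Z\subset V$ be closed of dimension at most $d-1$, let $Y_0\subsetneq V$ be closed, and let $\varepsilon>0$. Every test curve has a translate $f'$, not contained in $Y_0$, such that
$$\#f'^{-1}(Z)\le\varepsilon\deg f'.$$

*Proof.* Measure degrees with the ample bundle $\mathcal L=\mathcal O(\mathrm{pt})\boxtimes H$ on $\overline C\times\overline X_U$.

Choose a compact generating set $\Omega\supset U$ of $G$ with $\Omega=\Omega^{-1}=U\Omega U$. It defines a correspondence $\pi_1,\pi_2:R\to V$, acting trivially on $C$. Both maps are finite étale of degree $M=\#(U\backslash\Omega)$, and an involution of $R$ exchanges them. On functions on the scheme points of $V$, put
$$T=M^{-1}\pi_{1*}\pi_2^*,$$
where the push-forward is weighted by residue degrees.

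**Step 1: escape of mass.** Let $r\le d-1$, and let $\Sigma_r$ be the set of $r$-dimensional irreducible closed subvarieties of $V$. Give each $v\in\Sigma_r$ the weight $\deg v\ge1$. By (F2) and the projection formula, the inner product of $\ell^2(\Sigma_r,\deg)$ satisfies
$$\langle Tw,w'\rangle=M^{-1}\sum_{y}\deg(y)\,w(\pi_2y)\,w'(\pi_1y),$$
where $y$ runs over the $r$-dimensional subvarieties of $R$. So $T$ is a self-adjoint contraction, and it preserves $\sum_v w(v)\deg v$.

Suppose $Tw=\pm w$ with $0\ne w\in\ell^2$. Then $|w|$ attains its maximum on a finite set. Since $T$ is an average, this set is stable under the correspondence. The union of its members is a nonempty Hecke-stable closed set of dimension $r$. By (F4) it contains a fibre $\{x\}\times X_U$, which is impossible since $r<d$.

The spectral theorem now gives $T^nw\to0$ in $\ell^2$, and hence uniformly, for every $w\in\ell^2(\Sigma_r,\deg)$.

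**Step 2: a seminorm.** For $w:V(k)\to[0,\infty)$, let $\nu(w)$ be the infimum of the $t\ge0$ for which there is a closed $Y\subsetneq V$ such that
$$\sum_{P\in\Gamma(k)}w(f(P))\le t\deg f\quad\text{for every test curve }f\text{ not contained in }Y.$$
The function $\nu$ is monotone, subadditive and positively homogeneous.

If $f_i:\Gamma_i\to V$ are the translates of $f$ through $R$, then
$$\sum_P (Tw)(f(P))=\frac1M\sum_i\sum_{Q\in\Gamma_i(k)}w(f_i(Q)),\qquad \sum_i\deg f_i=M\deg f.\tag{1}$$
Replacing $Y$ by $\pi_1\pi_2^{-1}Y$ shows that $\nu(Tw)\le\nu(w)$.

There is a constant $c$ such that every reduced closed $D\subset V$ of pure dimension $r\le d-1$ satisfies
$$\nu(1_D)\le c\,(\deg D)^{1/2}.\tag{2}$$
To see this, recall that an irreducible projective variety of dimension $r$ and degree $\delta$ spans a vector space of dimension at most $\delta+r$. So if $\mathcal L^m$ is very ample, vanishing on $D$ imposes at most $(r+1)m^r\deg D$ conditions on its sections. On the other hand, $h^0(\mathcal L^m)\gg m^{d+1}$. Thus some nonzero section vanishes on $D$, with $m\le c(\deg D)^{1/2}$. A test curve outside its zero locus has at most $m\deg f$ points on $D$. This proves (2).

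**Step 3: $\nu(T^n1_Z)\to0$.** We use induction on $r=\dim Z$, starting with the empty set. We may assume $Z$ irreducible.

The constructible function $T^n1_Z\le1$ is supported on finitely many $r$-dimensional varieties $Z_1,\dots,Z_q$. Let $a_1\ge\dots\ge a_q>0$ be its generic values on them, and put $a_{q+1}=0$. Step 1 gives
$$\sum_j a_j\deg Z_j=\deg Z,\qquad a_1\to0\quad(n\to\infty).$$
For some closed $Z'$ of dimension less than $r$,
$$T^n1_Z\le w_n+1_{Z'},\qquad w_n=\sum_j(a_j-a_{j+1})1_{Z_1\cup\dots\cup Z_j}.$$
Since $\deg(Z_1\cup\dots\cup Z_j)\le(\deg Z)/a_j$, inequality (2) gives
$$\nu(w_n)\le c(\deg Z)^{1/2}\sum_j\frac{a_j-a_{j+1}}{\sqrt{a_j}}\le2c\,(a_1\deg Z)^{1/2}.$$
By induction, $\limsup_{m}\nu(T^{n+m}1_Z)\le\nu(w_n)$. Letting $n\to\infty$ proves the claim.

**Step 4: conclusion.** Choose $n$ with $\nu(T^n1_Z)<\varepsilon$, and a corresponding exceptional set $Y$. Enlarge $Y$ to contain the support of $T^n1_{Y_0}$.

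Only finitely many fibres $\{x\}\times X_U$ lie in $Y$. So by (F4) we may replace $f$ by a translate not contained in $Y$. Then none of its $n$-step translates $f_i$ lies in $Y_0$. Iterating (1) gives
$$\sum_i\#f_i^{-1}(Z)\le\varepsilon\sum_i\deg f_i,$$
so one of the $f_i$ has the required property. ∎

## 4. Counting points on a hypersurface

Let $W$ be as in Theorem 1.1, and let $\widetilde W\subset X_\infty$ be the preimage of its closure. For $\gamma\in G$, let $W_\gamma\subset X_U$ be the image of $\gamma\widetilde W$. It is a hypersurface stable under $\mathrm{GL}_g(\mathbb F_p)$.

**Proposition 4.1.** There are a level $U$, a finite union $W^*\subset X_U$ of hypersurfaces $W_\gamma$, a closed set $Y_0\subsetneq X_U$, and a constant $c_W>0$ with the following property. Every directed test curve with $f_X(\Gamma)\not\subset Y_0$ satisfies
$$\#f_X^{-1}(W^*)\ \ge\ c_W\deg f_X^*H-\chi(\Gamma).$$

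We need two lemmas.

**Lemma 4.2.** There is $\varphi\in k(X_0)^\times$ whose divisor on $X_0$ is supported on $\bigcup_\gamma W_\gamma$, and such that $\partial\varphi/\varphi\notin k$.

*Proof.* Let $\Phi$ be the group of functions satisfying the support condition. By (F4), the $W_\gamma$ have infinitely many distinct components.

The space $\operatorname{Pic}(X_0)\otimes\mathbb Q$ is finite-dimensional. Indeed, by de Jong's theorem $X_0$ has an alteration that is open in a smooth projective variety, and pullback is injective on $\operatorname{Pic}\otimes\mathbb Q$. That projective variety has finitely generated Néron–Severi group, and its $\operatorname{Pic}^0(k)$ is torsion.

It follows that $\Phi/k^\times$ has infinite rank. It is free, because it embeds in the divisor group of $\overline X_0$. The kernel of $d\log$ on $\Phi$ is $\Phi^p$, so $d\log\Phi$ is infinite.

Logarithmic forms that are independent over $\mathbb F_p$ are independent over $k$: apply the Cartier operator to a shortest relation with one coefficient equal to $1$. So some $\varphi\in\Phi$ has $d\log\varphi\notin\bigoplus k\,\theta_{ij}$.

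The $\mathrm{GL}_g(\mathbb F_p)$-conjugates of $\partial$ are the fields $\partial_v$ with $\theta_{ij}(\partial_v)=v_iv_j$, for $0\ne v\in\mathbb F_p^g$. They span the dual of $\bigoplus k\,\theta_{ij}$, also when $p=2$. Hence some $\partial_v\varphi/\varphi$ is nonconstant. Replace $\varphi$ by the corresponding conjugate. ∎

**Lemma 4.3.** If $F\subset k(X_\infty)$ is a $G$-stable subfield strictly containing $k$, then $k(X_\infty)$ is algebraic over $F$.

*Proof.* By (F4), the $G$-invariant functions are constant. So the kernel of the action of $G$ on $F$ is a proper normal subgroup, and lies in $\{\pm1\}$. Thus $U_0$ acts faithfully on $F$, and Galois theory gives $k(X_\infty)=F\cdot k(X_0)$.

The field $E=\overline F\cdot k(X_0)$ is finitely generated over $\overline F$. All $\ell$-power torsion of the universal abelian variety $B$ is rational over $E$.

Let $\tau:B_{0,E}\to B$ be the $E/\overline F$-trace, which has finite kernel. By the Lang–Néron theorem [Co], $B(E)/\tau B_0(\overline F)$ is finitely generated. The divisible group $B[\ell^\infty]$ therefore lies in the image of $\tau$, so $\tau$ is an isogeny.

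Since $B_0$ is ordinary, every finite subgroup scheme of $B_{0,\overline E}$ is a product of an étale and a multiplicative subgroup, and is defined over $\overline F$. Hence $B_{\overline E}$ is defined over $\overline F$, and so are its polarization and level structures. This means that $k(X_0)\subset\overline F$. ∎

*Proof of Proposition 4.1.* Take $\varphi$ from Lemma 4.2, and apply Lemma 4.3 to the field generated by the translates of $\partial\varphi/\varphi$. Since $\partial$ is $G$-invariant, there are translates $\varphi_1,\dots,\varphi_d$ of $\varphi$ such that the functions
$$\rho_i=\partial\varphi_i/\varphi_i$$
form a transcendence basis. Choose $U$ so that all $\varphi_i$ are defined on $X_U$. Choose $W^*$ to contain their zeros and poles.

Embed $\overline X_U$ by a power of $H$. Each affine coordinate satisfies a nonzero polynomial equation over $k[\rho_1,\dots,\rho_d]$. Let $Y_0$ contain $W^*$, the hyperplane at infinity, and the zeros of the leading coefficients of these equations.

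On a curve, the degree of a root of a nonzero polynomial is at most the sum of the degrees of its coefficients. So there is a constant $c'$ such that
$$\deg f_X^*H\le c'\sum_i\deg(\rho_i\circ f_X)\qquad\text{whenever }f_X(\Gamma)\not\subset Y_0.\tag{3}$$

Now let $f$ be directed. Then
$$d\log(\varphi_i\circ f_X)=(\rho_i\circ f_X)\,f_X^*\theta_{gg}.$$
Put $S=(\overline\Gamma\smallsetminus\Gamma)\cup f_X^{-1}(W^*)$. The left side is a section of $\Omega^1_{\overline\Gamma}(\log S)$. So is the nonzero form $f_X^*\theta_{gg}$, by (F3) and Lemma 2.1. A ratio of two sections of a line bundle has degree at most that of the bundle. Hence
$$\deg(\rho_i\circ f_X)\le\chi(\Gamma)+\#f_X^{-1}(W^*).$$
With (3), this proves the proposition for $c_W=1/(dc')$. ∎

## 5. Directed curves of large height

Put $\Lambda=\Lambda(A)=\Xi(A)$. Call $\xi\in\Lambda$ *admissible* if $\kappa_A(\xi,\xi)\ne0$. This depends only on $\xi$ modulo $p$.

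**Proposition 5.1.** Suppose an admissible vector exists. There are $c_1,c_2>0$ such that, for every large $n$, there is a directed test curve $f:\Gamma\to C\times X_0$ with
$$\chi(\Gamma)\le c_1p^n\deg f_C,\qquad \deg f_X^*H\ge c_2p^{2n}\deg f_C.$$
Moreover, there is an isogeny of multiplier $p^{2n}$ from $f_C^*A$ to the family defined by $f_X$.

### 5.1 Construction

Over $\overline K$, the group $A[p^\infty]$ is the product of its étale and multiplicative parts. So any two lattices $P,Q\subset\Lambda\otimes\mathbb Q_p$ determine an abelian variety $A(P,Q)$, with a $p$-power quasi-isogeny to $A$, such that
$$\Lambda(A(P,Q))=P,\qquad \Xi(A(P,Q))=Q.$$
If $P\subset P'$ and $Q'\subset Q$, the natural map $A(P,Q)\to A(P',Q')$ is an isogeny. Its pullback on differentials is induced by $Q'/pQ'\to Q/pQ$. Also
$$A(P,Q)^\vee=A(Q,P),\qquad A(pP,Q)\cong A(P,pQ)\cong A(P,Q)^{(p)}.\tag{4}$$

Suppose $P\subset\Lambda$. Then $A(\Lambda,P)$ is a quotient of $A$ by a multiplicative subgroup. Its dual is $A(P,\Lambda)$, and $A(P,P)$ is a quotient of the latter by a multiplicative subgroup. Thus the diagram
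$$A\longleftarrow A(P,\Lambda)\longrightarrow A(P,P)\tag{5}$$
is defined over the *separable* extension of $K$ corresponding to the stabilizer of $P$. By (4), the polarization of $A$ induces a principal polarization of $A(P,P)$. Applying (F3) to (5) gives
$$\kappa_{A(P,P)}(x,y)=\kappa_A(x,y)\qquad(x,y\in P).\tag{6}$$

For $\xi\in\Lambda\smallsetminus p\Lambda$ and $n\ge1$, put
$$P_n(\xi)=\mathbb Z_p\xi+p^n\Lambda,\qquad B_{n,\xi}=A(P_n(\xi),P_n(\xi)).$$
Let $\Gamma_{n,\xi}\to C$ be the connected finite étale cover given by the field of definition of $\xi\bmod p^{n+1}$.

Extend $\xi$ to a basis $\eta_1,\dots,\eta_{g-1},\xi$ of $\Lambda$. Galois acts trivially on $\Lambda/p$, so the basis $p^n\eta_1,\dots,p^n\eta_{g-1},\xi$ of $P_n(\xi)/p$ is rational over this cover. The variety $B_{n,\xi}$ inherits the level-$U_0$ structure of $A$, and it has good ordinary reduction on $\Gamma_{n,\xi}$. We obtain a test curve $\Gamma_{n,\xi}\to C\times X_0$.

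By (6), this curve is directed if $\xi$ is admissible. Multiplying the quasi-isogeny $A\to B_{n,\xi}$ by $p^n$ gives an isogeny of multiplier $p^{2n}$.

### 5.2 Ramification

Let $\mathcal B/\overline C$ be the semi-abelian model of $A$. The Cartier dual $\mathcal G_m$ of its $m$-th Frobenius kernel is finite flat over $\overline C$, with generic fibre $\Lambda/p^m$. It is a successive extension of the twists $\mathcal G_1^{(p^i)}$ for $0\le i<m$.

Let $e_v$ be the length at a place $v$ of the module of invariant differentials of $\mathcal G_1$. It vanishes for $v\in C$. The corresponding length $e$ for $\mathcal G_m$ satisfies
$$e\le(1+p+\dots+p^{m-1})e_v\le p^me_v.$$

The algebra $\mathcal R$ of $\mathcal G_m$ over the completed local ring $k[[\varpi]]$ is a finite flat complete intersection. By Tate's theorem [MR, Appendix], its different is the Fitting ideal of its module of differentials. That is, its trace dual is $\mathcal R^*=\varpi^{-e}\mathcal R$. The normalization $\widetilde{\mathcal R}$ satisfies $\widetilde{\mathcal R}^*\subset\mathcal R^*$, so its different contains $\varpi^e$.

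Take $m=n+1$. The Riemann–Hurwitz formula gives
$$\frac{\chi(\Gamma_{n,\xi})}{\deg(\Gamma_{n,\xi}/C)}\le\chi(C)+p^{n+1}\sum_ve_v.$$
This is the first inequality of Proposition 5.1.

### 5.3 Heights

Let $h(P,Q)=\deg\omega_{A(P,Q)}/[E:K]$, computed over any sufficiently large finite extension $E/K$. By (F2), $h(\Lambda,\Lambda)>0$. It remains to find, for each large $n$, an admissible $\xi$ with
$$h(P_n(\xi),P_n(\xi))\ge c_2p^{2n}.\tag{7}$$

The next lemma is closely related to the height inequalities of [GLP]. We give a direct proof.

**Lemma 5.2.**

1. $h(P,Q)=h(Q,P)$ and $h(pP,Q)=p\,h(P,Q)$.
2. Shrinking $P$ or $Q$ does not decrease $h(P,Q)$.
3. If $Q=Q_1\cap\dots\cap Q_m$, then $h(P,Q)\le\sum_ih(P,Q_i)$.

*Proof.* Part 1 follows from (4) and (F5).

Suppose $u:B\to B'$ induces an injection $\Xi(B')/p\to\Xi(B)/p$. By Lemma 2.1, $\mathcal E_B=(\Xi(B)/p)\otimes\mathcal O$ is a subsheaf of $\omega_B$ of colength $\deg\omega_B$. The map $\mathcal E_{B'}\to\mathcal E_B$ is a split injection, so $\omega_{B'}/\mathcal E_{B'}\to\omega_B/\mathcal E_B$ is injective. Hence $\deg\omega_{B'}\le\deg\omega_B$.

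For part 2, apply this to $A(P,Q)\to A(P',Q)$ and use symmetry. For part 3, apply it to $\prod_iA(P,Q_i)\to A(P,Q)$. ∎

**Proof of (7) for $g\ge3$.** If $x$ is admissible and $y$ is not, then one of $x\pm y$ is admissible, in every characteristic. So the admissible vectors span $\Lambda/p$, and $\Lambda$ has a basis $\zeta_1,\dots,\zeta_g$ of admissible vectors.

Let $Q_i\subset\Lambda$ consist of the vectors whose $i$-th coordinate is divisible by $p^n$. Then $\bigcap Q_i=p^n\Lambda$, and Lemma 5.2 gives
$$p^{2n}h(\Lambda,\Lambda)=h(p^n\Lambda,p^n\Lambda)\le\sum_{i,j}h(Q_i,Q_j).$$
Choose $(i,j)$ giving the largest term, and choose $m\notin\{i,j\}$. Then $P_n(\zeta_m)\subset Q_i\cap Q_j$. So (7) holds with $\xi=\zeta_m$ and $c_2=h(\Lambda,\Lambda)/g^2$. ∎

**Proof of (7) for $g=2$.** A line $e\subset Q/pQ$ generates a saturated line subbundle of $\omega_{A(P,Q)}$. Let $s(P,Q;e)$ be its degree and $t(P,Q;e)$ the degree of the quotient, normalized as for $h$. These numbers have the following properties.

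- They are nonnegative by Lemma 2.1, and their sum is $h(P,Q)$.
- Each is multiplied by $p$ under the Frobenius twists (4).
- Neither decreases when $P$ shrinks, because a nonzero map of line bundles does not decrease degree.
- For distinct lines $e_1,e_2$ in the same space,
$$s(e_1)\le t(e_2).\tag{8}$$
Equality holds exactly when the two subbundles have distinct fibres at every place.

Fix an admissible $\xi$. Put $P=P_n(\xi)$ and $P'=P_{n+1}(\xi)$. Let $e=P'/pP$, which is the line spanned by $\xi$ in $P/pP$. Let $e'=pP/pP'\subset P'/pP'$. Write $s_n,t_n$ for the two degrees at $(P,P;e)$, and $s',t'$ for those at $(P',P';e')$.

The map $pP/p^2P\to P'/pP'$ has kernel $pe$ and image $e'$. Also $P\subset p^{-1}P'$. These two facts give, respectively,
$$s(P,P';e')\ge pt_n,\qquad t(P,P';e')\ge t'/p.\tag{9}$$
Similarly, $pP\subset P'$, and the map $P/pP\to p^{-1}P'/P'$ has kernel $e$ and image $p^{-1}e'$. These give
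$$s(P',P;e)\le ps_n,\qquad t(P',P;e)\le s'/p.$$
Since $h(P,P')=h(P',P)$, we obtain $s'-t'\ge p^2(t_n-s_n)$. From (9) and $P'\subset P$ we also get $s'\ge pt_n$.

The line $e'$ differs from the line of $\xi$ in $P'/pP'$. So (8) gives $t_{n+1}\ge s'$ and $s_{n+1}\le t'$. Therefore
$$t_{n+1}-s_{n+1}\ge p^2(t_n-s_n),\qquad t_{n+1}\ge pt_n.\tag{10}$$
If $t_n>s_n$ for one admissible $\xi$ and one $n\ge1$, then (10) proves (7).

Suppose instead that $t_n\le s_n$ for all admissible $\xi$ and all $n\ge1$. Fix an admissible $\xi$ and a basis $\xi,\eta$ of $\Lambda$. The vectors $\xi+jp^n\eta$, for $0\le j<p$, are admissible and define the same lattice $P_n$. They span all the lines in $P_n/pP_n$ except $pP_{n-1}/pP_n$, where $P_0=\Lambda$. For any two of these lines, (8) gives
$$t(e_1)\le s(e_1)\le t(e_2)\le s(e_2)\le t(e_1).$$
So $s_n=t_n$, and the corresponding $p$ subbundles have pairwise distinct fibres everywhere.

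Let $K_n$ be the field of definition of $P_n$, so that $K_1=K$. An inertia group over $K_n$ permutes these $p$ subbundles. It acts trivially on the fibre of the Hodge bundle, because $B_{n,\xi}$ is semistable over $K_n$. Hence it fixes each of the $p$ lines, and therefore fixes $P_{n+1}$. Thus every $K_n/K$ is unramified at all places.

Over $K_{n+1}$, equation (6) and (F3) give a nonzero map from the square of the subbundle generated by $\xi$ to the logarithmic differentials. It follows that $2s_n\le\chi(C)$ for all $n$. But (10) gives
$$s_n=t_n\ge p^{n-1}t_1,\qquad t_1=\tfrac12h(P_1,P_1)>0.$$
This is a contradiction. ∎

This completes the proof of Proposition 5.1.

### 5.4 Existence of an admissible vector

**Lemma 5.3.** Suppose $\kappa_A\ne0$. If $p$ is odd, an admissible vector exists. If $p=2$, there is a family $A'/C'$ as in §2 that has an admissible vector and receives an isogeny of $2$-power multiplier from $A$ over a common finite cover of $C$ and $C'$.

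*Proof.* For odd $p$, this follows from the symmetry of $\kappa_A$. Suppose $p=2$ and no vector is admissible.

At a point of $C$ with uniformizer $\varpi$, let $q:\Lambda\times\Lambda\to1+\varpi k[[\varpi]]$ be the Serre–Tate parameter. It is symmetric, bimultiplicative and functorial, and $\kappa_A=\pm d\log q$ [Ka, Theorems 2.1 and 3.7.1].

Some $q(x,y)$ is not a square. The identity
$$q(x+y,x+y)=q(x,x)\,q(y,y)\,q(x,y)^2$$
then gives a vector $\xi\notin2\Lambda$ for which $q(\xi,\xi)$ is not a fourth power.

By (6), the map $\Gamma_{1,\xi}\to X_0$ has zero differential. It therefore factors through the relative Frobenius $\Gamma_{1,\xi}\to C'$, and defines a family $A'/C'$. By (5), the Serre–Tate parameter of $A'$ is the restriction of $q$ to $P_1(\xi)$, viewed in $k[[\varpi^2]]$. In that ring $q(\xi,\xi)$ is not a square. So $\xi$ is admissible for $A'$. ∎

## 6. Proofs of the main results

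*Proof of Theorem 1.1.* Replace $C$ by the normalization of a component of its preimage in $X_0$. The map $C\to X_0$ is generically an immersion, so $\kappa_A\ne0$ by (F3). The conclusion for the family $A'/C'$ of Lemma 5.3 implies the conclusion for $A/C$. We may therefore assume that an admissible vector exists.

Take $U,W^*,Y_0,c_W$ from Proposition 4.1. By Proposition 5.1, we can fix $n$ and a directed test curve $f:\Gamma\to C\times X_0$ such that
$$c_W\deg f_X^*H-\chi(\Gamma)=2\varepsilon\deg f\quad\text{with }\varepsilon>0.$$
Put $a=2n$, and lift $f$ to level $U$. By $(*)$ and Proposition 4.1, every translate $f'$ not contained in $C\times Y_0$ satisfies
$$\#f'^{-1}(C\times W^*)\ge2\varepsilon\deg f'.\tag{11}$$

Let $Z\subset C\times W^*$ be the closure of the set of pairs $(x,z)$ that admit an isogeny $A_x\to A_z$ of multiplier $p^a\ell^b$ for some $b$. Every point counted in (11) maps to $Z$. If $\dim Z\le d-1$, this contradicts Proposition 3.1. So $Z$ contains $C\times D$ for some component $D$ of $W^*$.

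By the definition of $W_\gamma$, there is an irreducible variety mapping finitely onto both $D$ and the ordinary part of the closure of $W$. Over it, the two abelian schemes are related by an isogeny of $\ell$-power multiplier. This correspondence carries the dense set of isogenous pairs in $C\times D$ to a dense set of pairs in $C\times W$ of the required kind. ∎

*Proof of Corollary 1.2.* Since $\dim\mathcal A_2=3$, the complementary dimensions are $(0,3)$ and $(1,2)$. The first case is Chai's theorem, and the second is Theorem 1.1. ∎

*Proof of Corollary 1.3.* Over a finite extension, $A$ is isogenous to a principally polarized fourfold. The moduli map of the latter is nonconstant. Otherwise $A$ would be geometrically isogenous to a constant ordinary variety, and hence isotrivial, as in the proof of Lemma 4.3. Let $C\subset\mathcal A_4$ be the image curve.

Let $W$ be a dense open part of the locus of Jacobians of smooth curves of genus $4$. It has dimension $9=\dim\mathcal A_4-1$, and it is generically ordinary [Ko]. By Theorem 1.1, infinitely many points of $C(k)$ are isogenous to points of $W$. They give infinitely many places. ∎
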